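\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\e{\varepsilon}
\def\d{\partial}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\T{{\mathcal T}}
\def\Sc{{\mathcal S}}
\def\D{{\mathcal D}}
\def\Lc{{\mathcal L}}
\def\be{{\mathbf e}}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{hyp}[theo]{Assumption}
\theoremstyle{remark}
\newtheorem*{rema}{{\sc Remark}}
\numberwithin{equation}{section}

\begin{document}
\title[Repeated focusing and unbounded Sobolev norms]{Nonlinear Schr\"odinger equations with harmonic potential: repeated focusing and unbounded Sobolev norms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Consider the defocusing cubic Schr\"odinger equation
\begin{equation}\label{eq:nls}
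i\d_t u+\frac12\Delta u=V(x)u+|u|^2u\ ,\qquad u_{\mid t=0}=u_0\ ,
\end{equation}
where $u:\R\times\R^n\to\C$ and $V$ is a harmonic trap. The conservation of mass and energy keeps $u$ bounded in $\Sigma=\{f\in H^1\,;\ xf\in L^2\}$. We prove that in dimensions two and three, the higher Sobolev norms of a generic solution are unbounded.

Bourgain \cite{Bo} asked whether a confined defocusing Schr\"odinger equation can have a solution whose $H^s$ norm is unbounded, for some $s>1$. On the two-dimensional torus, growth by an arbitrarily large finite factor was obtained in \cite{CKSTT}, and quantified in \cite{GK}. Unbounded solutions are known when one direction is left free, so that waves disperse (\cite{HPTV,HT}), for model equations (\cite{Hani,GG,ST}), and for harmonic oscillators driven by a time-dependent potential (\cite{FR,Ch}). For \eqref{eq:nls} itself, polynomial upper bounds are proved in \cite{PTV} when $n=2$, and we know of no earlier example of an unbounded solution.

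Our starting point is the work of Carles and Miller \cite{CM} on semiclassical equations with a quadratic potential and focusing data $\hbar^{-n/2}\varphi((x-x_0)/\hbar)$. There the nonlinearity acts only in a boundary layer around the focus, and its effect is given by a scattering operator. Their assumptions exclude a second point focus. For an isotropic trap the focus recurs every half period, and a fixed number of crossings is described by Carles in \cite{Ca}. Here we follow a weak focusing wave through an unbounded number of crossings, in the presence of another solution about which almost nothing is known.

\begin{hyp}\label{hyp}
The dimension, the potential and the regularity are as follows.\\
1. $n=2$ or $n=3$.\\
2. $V(x)=\frac12|x|^2+W(x)$, where $W\in\Sc(\R^n)$ is real-valued, possibly zero.\\
3. $s$ is a real number, $s>1$.
\end{hyp}

Let $P=\frac12(-\Delta+|x|^2)$, and let $\Sigma^s$ be the domain of $P^{s/2}$. We write $\|\cdot\|$ for the $L^2$ norm and $|D|=\sqrt{-\Delta}$. Recall (see e.g. \cite{YZ}) that
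\begin{equation}\label{eq:equiv}
\|f\|_{\Sigma^s}:=\|P^{s/2}f\|\approx \big\||D|^sf\big\|+\big\||x|^sf\big\|\ .
\end{equation}
For $u_0\in\Sigma^s$, the solution to \eqref{eq:nls} belongs to $C(\R;\Sigma^s)$ (Proposition~\ref{prop:exist}).

\begin{theo}\label{theo}
Under Assumption~\ref{hyp}, there is a dense $G_\delta$ subset of $\Sigma^s$ such that for every $u_0$ in this set, the solution to \eqref{eq:nls} satisfies
\begin{equation*}
\limsup_{t\to+\infty}\|u(t)\|_{H^s}=\limsup_{t\to-\infty}\|u(t)\|_{H^s}=+\infty\ .
\end{equation*}
\end{theo}

\begin{rema}
The condition $s>1$ cannot be weakened to $s\ge 1$, because of the energy. By density, unbounded solutions start arbitrarily close in $\Sigma^s$ to any given solution, for instance to zero or to a ground state.
\end{rema}

\begin{rema}
The proof gives no rate of growth. It gives data in $\Sigma^s$ for $s$ as large as we please, but not data in the Schwartz class. It uses the shape of the trap, and does not apply to the torus.
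\end{rema}

When $n=2$ and $W=0$, half a period of the flow is the scattering operator. This gives the following consequence.

\begin{cor}\label{cor}
Let $s>1$, and let $S:\psi_-\mapsto\psi_+$ be the scattering operator of the equation $i\d_t\psi+\frac12\Delta\psi=|\psi|^2\psi$ on $\R^2$. Then $S$ maps $\Sigma^s$ to itself, and $\sup_{k\ge0}\|S^kf\|_{\Sigma^s}=+\infty$ for all $f$ in a dense $G_\delta$ subset of $\Sigma^s$.
\end{cor}

As in \cite{Hani,GG}, we use Baire's theorem. We must then show that the solutions issued from a ball of $\Sigma^s$ cannot obey a common bound. The difficulty is that the centre $u_0$ of the ball is arbitrary, so its solution cannot be described for large times. We perturb $u_0$ by $\e^sG_\e\varphi$, where
\begin{equation}\label{eq:G}
G_\e\varphi(x)=\frac1{\e^{n/2}}\,\varphi\Big(\frac{x-\be/\e}{\e}\Big)\ ,\qquad \be=(1,0,\dots,0)\ .
\end{equation}
In the variable $\e x$, this is the focusing datum of \cite{CM} with $\hbar=\e^2$ and $x_0=\be$. Almost all its rays stay at a distance of order $1/\e$ from the origin. At that distance, the bound which we wish to contradict makes the whole solution as small as the perturbation. We can then take a weak limit at the focus, in the spirit of \cite{BG}, and everything but the profile disappears. Over $\e^{n-2-2s}$ crossings, the profile follows the continuous resonant equation of Faou, Germain and Hani \cite{FGH}, whose link with the harmonic oscillator is studied in \cite{GHT}.

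It remains to show that the resonant equation can multiply the $H^s$ norm by an arbitrarily large factor. We do this with a Gaussian and a weak wave of low frequency located far from it. The Gaussian makes the weak wave turn slowly in phase space, until its position has become its frequency.

The plan is the following. Section~\ref{sec:lin} contains two linear estimates, and Section~\ref{sec:exist} the existence results. The resonant equation is derived in Section~\ref{sec:cross}, and its growing solutions are built in Section~\ref{sec:growth}. The theorem and its corollary are deduced in Section~\ref{sec:end}.

\section{The linear equation}\label{sec:lin}

Set $U(t)=e^{-itP}$ and $U_0(t)=e^{it\Delta/2}$. The group $U$ is isometric on $\Sigma^s$. Up to constants of modulus one, $U(\pi/2)$ is the Fourier transform and $U(\pi)$ is the reflection $f\mapsto f(-\,\cdot)$. For $|t|<\pi/2$, the lens transform reads
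\begin{equation}\label{eq:lens}
U(t)f(x)=\frac{e^{-\frac i2|x|^2\tan t}}{(\cos t)^{n/2}}\,\big(U_0(\tan t)f\big)\Big(\frac x{\cos t}\Big)\ .
\end{equation}
In particular,
\begin{equation}\label{eq:lensG}
\begin{split}
&U(t)G_\e f(x)=\frac{e^{-\frac i2|x|^2\tan t}}{(\e\cos t)^{n/2}}\,\big(U_0(T)f\big)(Y)\ ,\\
&\text{where}\quad T=\frac{\tan t}{\e^2}\ ,\quad Y=\frac{\e x-\be\cos t}{\e^2\cos t}\ .
\end{split}
\end{equation}

Let $\D$ be the space of functions $f$ such that $\widehat f\in C_c^\infty(\R^n\setminus\R\be)$. Since $n\ge2$, it is dense in $L^2$. We have removed the directions of the rays which pass through the origin. Write $d(t)=\operatorname{dist}(t,\pi\Z)$.

\begin{lem}\label{lem:avoid}
Let $f\in\D$ and $F^\e(t)=U(t)G_\e f$. There is $c\in\,]0,1/2[$ such that, uniformly in $t\in\R$,
\begin{equation*}
\sup_{|x|\le c/\e}|F^\e(t,x)|=O(\e^\infty)\ ,\qquad
\|F^\e(t)\|_{L^\infty}\lesssim\e^{-n/2}\Big\langle\frac{d(t)}{\e^2}\Big\rangle^{-n/2}.
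\end{equation*}
\end{lem}
\begin{proof}
By periodicity and continuity we may assume $|t|<\pi/2$. The second estimate follows from \eqref{eq:lensG}, since $|U_0(T)f|\lesssim\langle T\rangle^{-n/2}$ and $\langle T\rangle\cos t\gtrsim\langle t/\e^2\rangle$. For the first one, $U_0(T)f(Y)$ is an integral of $\widehat f(\xi)$ with the phase
$$\frac1{\e^2\cos t}\Big((\e x-\be\cos t)\cdot\xi-\frac{|\xi|^2}2\sin t\Big)\ .$$
On the support of $\widehat f$, the vectors $\be$ and $\xi$ are independent. Hence $|\be\cos t+\xi\sin t|\ge2c$ there, for some $c>0$ and all $t$. If $|\e x|\le c$, the $\xi$-gradient of the bracket has modulus at least $c$. Integrations by parts give $|U_0(T)f(Y)|\lesssim(\e^2\cos t)^k$ for every $k$.
\end{proof}

\begin{lem}\label{lem:stri}
If $n=2$ and $\sigma\ge0$, then $\|\langle x\rangle^\sigma U(t)f\|_{L^4([0,\pi]\times\R^2)}\lesssim\|f\|_{\Sigma^\sigma}$.
\end{lem}
\begin{proof}
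For $\sigma=0$, \eqref{eq:lens} reduces this to the Strichartz inequality
\begin{equation}\label{eq:stri}
\|U_0(t)f\|_{L^4(\R\times\R^2)}\lesssim\|f\|\ .
\end{equation}
For integer $\sigma$, use the Heisenberg observable $U(-t)xU(t)=x\cos t-i\sin t\,\nabla$. It shows that $x^\alpha U(t)f$ is a finite sum of terms $U(t)x^\beta\d^\gamma f$, $|\beta|+|\gamma|\le|\alpha|$, with bounded coefficients depending only on $t$. Complex interpolation gives the other values of $\sigma$.
\end{proof}

\section{Existence results}\label{sec:exist}

\subsection{The equation with potential}
We use the standard theory in $\Sigma$ (\cite[Section~9.2]{Caz}, \cite[Section~3]{CM}). For $u_0\in\Sigma$, \eqref{eq:nls} has a unique solution $u\in C(\R;\Sigma)$ such that $u,\nabla u,xu\in L^{8/n}_{loc}(\R;L^4)$. For each $t$, the map $u_0\mapsto u(t)$ is continuous on $\Sigma$. Mass and energy are conserved, so $u$ is bounded in $\Sigma$. Consequently, the above space-time norms are bounded uniformly over time intervals of length $\pi$.

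\begin{prop}\label{prop:exist}
Let $u_0\in\Sigma^s$.\\
1. We have $u\in C(\R;\Sigma^s)$, and $\|u(t')\|_{\Sigma^s}\le C\|u(t)\|_{\Sigma^s}$ for $|t-t'|\le\pi$, with $C$ independent of $t$.\\
2. If $u$ is bounded in $H^s$ for $t\ge0$, then it is bounded in $\Sigma^s$ for $t\geq0$.
\end{prop}
\begin{proof}
Let $\varrho(t)=1+\|\langle x\rangle^{1/4}u(t)\|_{L^\infty}^2$. The Gagliardo--Nirenberg inequality on unit balls gives $\|\langle x\rangle^{1/4}u\|_{L^\infty}\lesssim\|\langle x\rangle u\|_{L^4}+\|\nabla u\|_{L^4}$. So the integrals of $\varrho$ over intervals of length $\pi$ are uniformly bounded. By \eqref{eq:equiv} and the tame estimate for products in $H^s$,
\begin{equation}\label{eq:tame}
\big\|(W+|u|^2)u\big\|_{\Sigma^s}\lesssim\varrho(t)\Big(\|u\|_{H^s}+\big\|\langle x\rangle^{s-1/2}u\big\|\Big)\ .
\end{equation}
The first point follows from Duhamel's formula for $U$ and Gronwall's lemma, by the usual persistence of regularity argument.

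For the second point, let $M(T)=\sup_{[0,T]}\|u\|_{\Sigma^s}$. We have $\||x|^sU(\pi/2)f\|=\||D|^sf\|$. Write Duhamel's formula between $t-\pi/2$ and $t$, and use \eqref{eq:tame}, H\"older's inequality and the conservation of mass. We get $M(T)\le C+CM(T)^{1-1/(2s)}$, with $C$ independent of $T$.
\end{proof}

\subsection{The resonant equation}
Define
\begin{equation}\label{eq:T}
\T(f_1,f_2,f_3)=2\int_\R U_0(-T)\Big(U_0(T)f_1\,\overline{U_0(T)f_2}\,U_0(T)f_3\Big)dT\ ,
\end{equation}
and $\T(f)=\T(f,f,f)$. The resonant equation is
\begin{equation}\label{eq:CR}
i\d_\tau\psi=\T(\psi)\ ,\qquad\psi_{\mid\tau=0}=\varphi\ .
\end{equation}
If $n=2$, let $Z=L^2(\R^2)$. If $n=3$, write $x=(x',x_3)$ and let $Z=L^2(\R^2_{x'};H^1(\R_{x_3}))$. In both cases $H^s\subset Z$. When $n=3$ and $0\le\lambda\le1$, we also define $\T^\lambda$ by \eqref{eq:T}, with $\Delta$ replaced by $\Delta_{x'}+\lambda\d_3^2$.

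\begin{lem}\label{lem:Z}
The real-trilinear map $\T$ is bounded from $Z^3$ to $Z$. If $n=3$, the same holds for $\T^\lambda$, uniformly in $\lambda$, and $\T^\lambda(f)\to\T^0(f)$ in $Z$ as $\lambda\to0$, for every $f\in Z$.
\end{lem}
\begin{proof}
For $n=2$, use \eqref{eq:stri} and its dual. By Minkowski's inequality, both estimates extend to functions with values in the Hilbert space $H^1(\R_{x_3})$. This space is an algebra. On it, $e^{i\lambda T\d_3^2/2}$ is unitary and tends strongly to the identity as $\lambda\to0$. The uniform bound follows, and the limit follows by dominated convergence in $L^4_{T,x'}H^1_{x_3}$ and $L^{4/3}_{T,x'}H^1_{x_3}$.
\end{proof}

Thus \eqref{eq:CR} is an ordinary differential equation in $Z$. In particular, by Gronwall's lemma, its integral form has at most one solution in $L^\infty([0,\tau_1];Z)$.

\section{Repeated focus crossings}\label{sec:cross}

Let $u_0\in\Sigma^s$ and $\varphi\in\Sc(\R^n)$. Let $u^\e$ be the solution to \eqref{eq:nls} with initial datum $u_0+\e^sG_\e\varphi$. Define its profile $\psi^\e$, and the size $\omega$ of the effect of one crossing, by
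\begin{equation*}
u^\e(t)=\e^sU(t)G_\e\psi^\e(t)\ ,\qquad\omega=\e^{2s+2-n}\ .
\end{equation*}

\begin{prop}\label{prop:cross}
Assume that $\|u^\e(t)\|_{\Sigma^s}\le M$ for all $t\ge0$ and all small $\e$. Let $\psi\in C^1([0,\tau_1];Z)$ solve \eqref{eq:CR}. Then for $0\le\tau\le\tau_1$, $\psi^\e(2\pi\tau/\omega)$ tends to $\psi(\tau)$ in $\Sc'$ as $\e\to0$, and
$$\big\||D|^s\psi(\tau)\big\|\le C_0M\ ,$$
where $C_0$ depends only on $n$ and $s$.
\end{prop}

Since $U(t)$ is isometric on $\Sigma^s$, the assumption and \eqref{eq:equiv} give, for $t\ge0$,
\begin{equation}\label{eq:apriori}
\big\||D|^s\psi^\e(t)\big\|+\big\||\be+\e^2y|^s\psi^\e(t)\big\|\le C_0M\ ,\qquad\|\psi^\e(t)\|\lesssim\e^{-s}\ ,
\end{equation}
where $y$ is the variable of the profile. In the rest of this section, implicit constants may depend on $M$ and on the test function.

\subsection{Outside the boundary layers}
Fix $f\in\D$, and let $F^\e$ and $c$ be as in Lemma~\ref{lem:avoid}. Equation \eqref{eq:nls} gives
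\begin{equation}\label{eq:j}
i\frac d{dt}\langle\psi^\e(t),f\rangle=j^\e(t):=\e^{-s}\big\langle(W+|u^\e|^2)u^\e(t),F^\e(t)\big\rangle\ .
\end{equation}
Let $0\le \vartheta\le1$ be smooth and radial, equal to $0$ for $|x|\le c/2$ and to $1$ for $|x|\ge c$. Set $u_\sharp^\e=\vartheta(\e x)u^\e$. The function $(W+|u^\e|^2)u^\e$ is bounded in $L^1$, and $W=O(\e^\infty)$ for $|x|\ge c/\e$. So Lemma~\ref{lem:avoid} yields
\begin{equation}\label{eq:jsharp}
j^\e=\e^{-s}\big\langle|u_\sharp^\e|^2u_\sharp^\e,F^\e\big\rangle+O(\e^\infty)\ .
\end{equation}
We have $\|u_\sharp^\e\|\lesssim\e^s$ and $\|u_\sharp^\e\|_{H^s}\lesssim1$. By the Gagliardo--Nirenberg inequality,
\begin{equation}\label{eq:L3}
\|u_\sharp^\e(t)\|_{L^3}^3\lesssim\e^{3s-n/2}\ .
\end{equation}

\begin{lem}\label{lem:out}
For every interval $I\subset\R_+$ of length at most $\pi$ and every $R\ge1$,
\begin{equation*}
\int_I|j^\e|\,dt\lesssim\omega\ ,\qquad\int_{I\cap\{d(t)\ge R\e^2\}}|j^\e|\,dt\lesssim\omega\big(R^{-1/4}+\e\big)\ .
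\end{equation*}
\end{lem}
\begin{proof}
If $n=3$, then \eqref{eq:jsharp}, \eqref{eq:L3} and Lemma~\ref{lem:avoid} give
$$|j^\e(t)|\lesssim\omega\,\e^{-2}\langle d(t)/\e^2\rangle^{-3/2}+O(\e^\infty)\ ,$$
and we integrate. If $n=2$, then $H^s\subset L^\infty$, so $(W+|u^\e|^2)u^\e$ is bounded in $\Sigma^s$. By Duhamel's formula and Lemma~\ref{lem:stri}, $\langle x\rangle^su^\e$ is bounded in $L^4(I\times\R^2)$, uniformly in $I$ and $\e$. Hence $\|u^\e_\sharp\|_{L^4(I\times\R^2)}\lesssim\e^s$. On the other hand,
$$\|F^\e(t)\|_{L^4}^4\le\|f\|^2\|F^\e(t)\|^2_{L^\infty}\lesssim\e^{-2}\langle d(t)/\e^2\rangle^{-2}.$$
H\"older's inequality in \eqref{eq:jsharp} completes the proof.
\end{proof}

\subsection{The weak limit}
Let $\psi_\flat^\e$ be the product of $\psi^\e$ with the indicator function of $\{|y|\le\e^{-2}/2\}$. By \eqref{eq:apriori}, $\psi^\e_\flat(t)$ is bounded in $L^2$, and $\langle\psi^\e-\psi_\flat^\e,f\rangle=O(\e^\infty)$ for every $f\in\Sc$. For $f\in\D$, \eqref{eq:j} and Lemma~\ref{lem:out} give
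$$\big|\langle\psi_\flat^\e(t)-\psi_\flat^\e(t'),f\rangle\big|\lesssim\omega\big(1+|t-t'|\big)\ .$$
Since $\D$ is dense in $L^2$, the proof of Ascoli's theorem applies. From any sequence $\e\to0$ we can extract a subsequence, and find a bounded, weakly continuous map $\Psi:\R_+\to L^2$, such that
\begin{equation}\label{eq:weak}
\psi^\e(t_\e)\to\Psi(\tau)\ \text{ in }\Sc'\quad\text{whenever }t_\e\geq0\text{ and }\frac{\omega t_\e}{2\pi}\to\tau\ .
\end{equation}
By \eqref{eq:apriori}, $\||D|^s\Psi(\tau)\|\le C_0M$, so $\Psi\in L^\infty(\R_+;Z)$. Moreover $\Psi(0)=\varphi$. Indeed, the contribution of $u_0$ to $\psi_\flat^\e(0)$ has norm at most $\e^{-s}\|u_0\|_{L^2(|x|\ge1/(2\e))}$, which tends to zero because $|x|^su_0\in L^2$.

\subsection{Inside the boundary layers}
\begin{lem}\label{lem:in}
Let $f\in\D$, and let $k=k_\e\ge1$ be integers such that $\omega k/2\to\tau$. Then along the subsequence,
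$$\frac1\omega\int_{k\pi-\pi/2}^{k\pi+\pi/2}j^\e(t)\,dt\longrightarrow\frac12\big\langle\T(\Psi(\tau)),f\big\rangle\ .$$
\end{lem}
\begin{proof}
Write $t=k\pi+t'$ and $\tan t'=\e^2T$, and set
$$z^\e(T)=U_0(T)\psi^\e(t)\ ,\qquad\vartheta^\e(T,Y)=\vartheta\big((\be+\e^2Y)\cos t'\big)\ .$$
The operator $U(k\pi)$ commutes with the nonlinearity and with the cut-off. Apply \eqref{eq:lensG} to $u^\e$ and to $F^\e$, and note that $dt=\e^2\cos^2t'\,dT$. The main term of \eqref{eq:jsharp}, multiplied by $dt/\omega$, becomes
\begin{equation}\label{eq:inner}
(\cos t')^{2-n}\big\langle|\vartheta^\e z^\e|^2\vartheta^\e z^\e,U_0(T)f\big\rangle\,dT\ .
\end{equation}
The same change of variables shows that $\vartheta^\e z^\e(T)$ is bounded in $L^2\cap L^3$, by \eqref{eq:L3}.

Fix $T$. Then $t'\to0$, and $\vartheta^\e=1$ on any given ball for small $\e$, since $c<1/2$. Thus $z^\e(T)$ is bounded in $L^2_{loc}$, and $\||D|^sz^\e(T)\|\le C_0M$ by \eqref{eq:apriori}. It is therefore bounded in $H^s_{loc}$. By \eqref{eq:weak} it tends to $U_0(T)\Psi(\tau)$ in $\Sc'$, hence in $L^3_{loc}$ by Rellich's theorem. Since $U_0(T)f$ vanishes at infinity, the bracket in \eqref{eq:inner} converges to
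$$\big\langle|U_0(T)\Psi(\tau)|^2U_0(T)\Psi(\tau),U_0(T)f\big\rangle\ .$$
The bracket is uniformly bounded, so we can pass to the limit in the integral over $|t'|\le R\e^2$. The rest of the integral is $O(R^{-1/4}+\e)$ by Lemma~\ref{lem:out}. Finally, let $R\to+\infty$.
\end{proof}

\subsection{Conclusion}
Integrate \eqref{eq:j} between $0$ and $2\pi\tau/\omega$, and split the integral into periods. Two consecutive crossings are separated by $\omega/2$ in the variable $\tau$, and the two incomplete periods contribute $O(\omega)$. By Lemmas~\ref{lem:out} and \ref{lem:in} and dominated convergence,
$$i\langle\Psi(\tau)-\varphi,f\rangle=\int_0^\tau\big\langle\T(\Psi(\tau')),f\big\rangle\,d\tau'\ ,\qquad f\in\D\ .$$
By density this holds for all $f\in L^2$. So $\Psi$ solves \eqref{eq:CR}, and $\Psi=\psi$ on $[0,\tau_1]$ by uniqueness. The limit does not depend on the subsequence, and Proposition~\ref{prop:cross} is proved.

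\section{Growth for the resonant equation}\label{sec:growth}

\begin{prop}\label{prop:growth}
For all $\delta_1,M_1>0$, there exist $\varphi\in\Sc(\R^n)$, $\tau_1>0$ and a solution $\psi\in C^1([0,\tau_1];Z)$ to \eqref{eq:CR} such that
$$\|\varphi\|_{H^s}\le\delta_1\ ,\qquad\big\||D|^s\psi(\tau_1)\big\|\ge M_1\ .$$
\end{prop}

If $\psi$ is a solution, so is $\lambda\psi(\lambda^2\tau)$ for $\lambda>0$. It is therefore enough to make the ratio $\||D|^s\psi(\tau_1)\|/\|\varphi\|_{H^s}$ arbitrarily large. We take $n=2$ until Section~\ref{sec:3d}.

\subsection{Radial functions}
By \eqref{eq:lens},
\begin{equation}\label{eq:T2}
\T(f_1,f_2,f_3)=2\int_0^\pi U(-t)\Big(U(t)f_1\,\overline{U(t)f_2}\,U(t)f_3\Big)dt\ ,
\end{equation}
and the integrand is $\pi$-periodic. Set $\|f\|_S=\|U(t)f\|_{L^4([0,\pi]\times\R^2)}$. Then
\begin{equation}\label{eq:S}
\|f\|_S\lesssim\|f\|\ ,\qquad\|\T(f_1,f_2,f_3)\|\lesssim\|f_1\|_S\|f_2\|_S\|f_3\|_S\ .
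\end{equation}

The operators $U(t)$ and $U_0(t)$ generate a three-dimensional Lie group $\mathcal G$ of unitary operators, acting smoothly on $\Sc$. Its generators are the real combinations of $\Delta$, $|x|^2$ and $i(x\cdot\nabla+1)$. By \eqref{eq:T} and \eqref{eq:T2}, we have $g\T(f_1,f_2,f_3)=\T(gf_1,gf_2,gf_3)$ for $g\in\mathcal G$; these symmetries are known from \cite{FGH,GHT}. Hence for each generator $K$,
\begin{equation}\label{eq:leib}
iK\T(f_1,f_2,f_3)=\T(iKf_1,f_2,f_3)+\T(f_1,iKf_2,f_3)+\T(f_1,f_2,iKf_3)\ .
\end{equation}
With $K=P$, this gives $\|P^k\T(f)\|\lesssim\|f\|^2\|P^kf\|$ by interpolation. Since \eqref{eq:CR} conserves the mass, radial Schwartz data have global solutions, which are radial and smooth with values in $\Sc$.

Let $L_j$ be the Laguerre polynomials. The functions
$$h_j(x)=\pi^{-1/2}L_j(|x|^2)e^{-|x|^2/2}\ ,\qquad j\ge0\ ,$$
form an orthonormal basis of the radial functions, and $Ph_j=(2j+1)h_j$. We write $f_j=\langle f,h_j\rangle$, and denote by $\Pi$ the projection on the modes $j\ge2$. Define $K_+h_j=(j+1)h_{j+1}$ and $K_-h_j=jh_{j-1}$. The recurrence relation of the $L_j$'s gives
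\begin{equation}\label{eq:Delta}
|x|^2=P-K_+-K_-\ ,\qquad-\Delta=P+K_++K_-\ .
\end{equation}
Taking a commutator with $P$, we see that $K_b:=bK_++\bar bK_-$ is a generator of $\mathcal G$ for every $b\in\C$.

From \eqref{eq:T2},
\begin{equation}\label{eq:rule}
\T(h_j,h_k,h_l)=2\pi\Big(\int h_jh_kh_lh_{j-k+l}\,dx\Big)h_{j-k+l}\ ,
\end{equation}
with the value zero if $j-k+l<0$. The generating function of the $L_j$'s yields $\sum z_1^jz_2^k\int_0^\infty L_jL_ke^{-2\rho}d\rho=(2-z_1-z_2)^{-1}$. Therefore $\T(h_0)=h_0$, and the operator $A=2\T(h_0,h_0,\cdot)$ satisfies
\begin{equation}\label{eq:aj}
Ah_j=a_jh_j\ ,\qquad a_j=\frac2{4^j}\binom{2j}j=\frac2{\sqrt{\pi j}}\Big(1-\frac1{8j}+O(j^{-2})\Big)\ ,
\end{equation}
the expansion being for $j\to\infty$. Since $a_j-a_{j+1}=a_j/(2j+2)$, the sequence $(a_j)$ is decreasing and convex, and
\begin{equation}\label{eq:comm}
\big\|[K_b,A]\big\|_{L^2\to L^2}+\big\|[K_b,\Pi]\big\|_{L^2\to L^2}\lesssim|b|\ .
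\end{equation}

It is convenient to represent a radial function $f$ by $\sum_{j\ge0}f_je^{ij\theta}$, on the circle with the measure $d\theta/2\pi$. With $D_\theta=-i\d_\theta$, we then have
\begin{equation}\label{eq:circle}
K_b=2\operatorname{Re}(be^{i\theta})D_\theta+be^{i\theta}\ ,\qquad-\Delta=2(1+\cos\theta)D_\theta+1+e^{i\theta}\ .
\end{equation}
We extend $\Pi$ to all functions on the circle, as the projection on the frequencies $j\ge2$. By \eqref{eq:circle}, a wave on the modes $j\approx N$ has small spatial frequency if it lives near $\theta=\pi$, and frequency about $2\sqrt N$ if it lives near $\theta=0$.

The next lemma gives a gain of almost $N^{-1/4}$ over the Strichartz inequality. This gain is what allows every $s>1$.

\begin{lem}\label{lem:L4}
Let $\alpha$ and $\Phi-\theta$ be smooth and $2\pi$-periodic, with $\Phi$ real and $\|\Phi'-1\|_{C^2}$ smaller than a suitable absolute constant. For every integer $N\ge2$,
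$$\big\|\Pi\big(\alpha e^{iN\Phi}\big)\big\|_S\lesssim\|\alpha\|_{C^1}N^{-1/4}\log N\ .$$
\end{lem}
\begin{proof}
Assume $\|\alpha\|_{C^1}=1$. Up to a phase, $U(t)$ is a translation in $\theta$, which preserves the assumptions. The Fourier coefficients $w_j$ of $\alpha e^{iN\Phi}$ are $O(1/N)$ for $j=0,1$. So it suffices to bound $\sum_{j\ge0}w_jh_j$ in $L^4(\R^2)$.

Put $\rho=|x|^2$ and $\theta=2\operatorname{arccot}\zeta$, $\zeta\in\R$. For $j\ge0$,
$$\frac{e^{ij\theta}}{1+i\zeta}=\frac{(i\zeta-1)^j}{(i\zeta+1)^{j+1}}=\frac12\int_0^\infty L_j(\rho)e^{-\rho/2}e^{-i\rho\zeta/2}d\rho\ .$$
For $j<0$, the left hand side is the Fourier transform of a function supported in $\rho\le0$. Thus for $\rho>0$, in the $L^2$ sense,
$$\sum_{j\ge0}w_jL_j(\rho)e^{-\rho/2}=\frac1{2\pi}\int_\R e^{i\rho\zeta/2+iN\Phi(\theta)}\frac{\alpha(\theta)}{1+i\zeta}\,d\zeta\ .$$
We estimate this integral in $L^4(d\rho)$. The second $\zeta$-derivative of the phase is $4N(\zeta\Phi'+\Phi'')(1+\zeta^2)^{-2}$. The $\zeta$-derivative of $\zeta\Phi'+\Phi''$ lies in $[1/2,3/2]$, so this function has a single zero $\zeta_0$, with $|\zeta_0|\le1$. The second derivative of the phase is then of size $N|\zeta-\zeta_0|\langle\zeta\rangle^{-4}$.

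Consider an interval $\ell\le\pm(\zeta-\zeta_0)\le2\ell$. By van der Corput's lemma (\cite[Chapter~VIII]{Stein}), its contribution is $O(\langle\ell\rangle(N\ell)^{-1/2})$ in $L^\infty(d\rho)$. By Plancherel's theorem, it is $O(\ell^{1/2}\langle\ell\rangle^{-1})$ in $L^2(d\rho)$. It is therefore $O(N^{-1/4})$ in $L^4(d\rho)$. The region $N^{-1/3}\le|\zeta-\zeta_0|\le N$ is covered by $O(\log N)$ such intervals. On its complement, the amplitude is $O(N^{-1/4})$ in $L^{4/3}(d\zeta)$, and we use the Hausdorff--Young inequality.
\end{proof}

\subsection{Initial data and modulation}
Fix $\kappa\in\,]0,1/4]$, and a smooth function $\alpha_0$ on the circle, of unit $L^2$ norm, supported in $|\theta-\pi|\le\kappa$. Let $N$ be a large integer. From now on, implicit constants may depend on $s$, $\kappa$ and $\alpha_0$, but not on $N$. Set
\begin{equation*}
m=(\kappa^2N)^{-s},\quad\eta=m^{1/2}N^{-1/4}(\log N)^2,\quad\tau_1=(\pi N)^{3/2},\quad\delta=\eta^2N^{3/2}.
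\end{equation*}
Because $s>1$, we have $\delta=mN(\log N)^4\to0$ as $N\to\infty$. For large $N$ we also have $m\le\eta$, $m\le\delta$ and $\eta=o(m^{1/2})$. Let $\psi$ solve \eqref{eq:CR} with
$$\varphi=h_0+r^0\ ,\qquad r^0=m^{1/2}\,\Pi\big(\alpha_0e^{iN\theta}\big)\ .$$
We have $\|r^0\|=m^{1/2}(1+o(1))$. On the support of $\alpha_0$, $2(1+\cos\theta)\le\kappa^2$. So by \eqref{eq:circle}, for a fixed integer $k\ge s/2$ and large $N$, $\|\Delta^kr^0\|\le2(\kappa^2N)^km^{1/2}$. By interpolation $\||D|^sr^0\|\le2$, and
\begin{equation}\label{eq:initial}
\|\varphi\|_{H^s}\le C_s\ ,\qquad\text{with }C_s\text{ independent of }\kappa\text{ and }N.
\end{equation}

The Gaussian has to supply the kinetic energy gained by the weak wave, so it moves along its orbit under $\mathcal G$. We follow this motion by modulation, as in \cite{We}. Write $\psi=gv$, where $g(\tau)\in\mathcal G$ solves
\begin{equation}\label{eq:g}
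i\d_\tau g=gK_b\ ,\quad g(0)=\mathrm{Id}\ ,\qquad bv_0+2\bar bv_2=\T(v)_1\ .
\end{equation}
As long as $|v_0|>2|v_2|$, the last relation defines $b\in\C$ as a smooth function of $\tau$ and $g$, so \eqref{eq:g} is an ordinary differential equation on $\mathcal G$. The function $v$ solves $i\d_\tau v=\T(v)-K_bv$, and the choice of $b$ gives $\d_\tau v_1=0$. Hence
$$v=v_0h_0+r\ ,\qquad r=\Pi r\ ,\qquad r(0)=r^0\ .$$

We argue by continuity. Let $\tau'\le\tau_1$ be such that $g$ is defined on $[0,\tau']$ and, on this interval,
\begin{equation}\label{eq:boot}
\|r\|\le2m^{1/2}\ ,\qquad\|r\|_S\le\eta\ .
\end{equation}
By Lemma~\ref{lem:L4}, these inequalities are strict at $\tau=0$ for large $N$. All the estimates below are on $[0,\tau']$, and are uniform in $\tau'$.

By the conservation of mass, $\mu:=|v_0|^2=1+O(m)$. By \eqref{eq:rule},
$$\T(v)=\mu v_0h_0+\mu Ar+\bar v_0\T(r,h_0,r)+2v_0\T(h_0,r,r)+\T(r)\ .$$
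The first two terms have no component on $h_1$. Using \eqref{eq:S}, we obtain
\begin{equation}\label{eq:b}
|b|\lesssim\eta^2\ ,\qquad i\d_\tau v_0=\mu v_0+O(\eta^2)\ .
\end{equation}
In particular, $g$ stays within $O(\delta)$ of the identity in $\mathcal G$. The equation for $r$ is
\begin{equation}\label{eq:r}
\begin{split}
&i\d_\tau r=\Lc r+Q+\Pi\T(r)\ ,\qquad\Lc=\mu A-\Pi K_b\Pi\ ,\\
&Q=\bar v_0\T(r,h_0,r)+2v_0\Pi\T(h_0,r,r)\ .
\end{split}
\end{equation}
The operator $\Lc$ is symmetric, $\|Q\|\lesssim\eta^2$ and $\|\T(r)\|\lesssim\eta^3$.

\subsection{The quadratic terms}
We remove $Q$ by a normal form, in the manner of \cite{Sh}.

\begin{lem}\label{lem:nf}
There is a $C^1$ function $B=\Pi B$ of $\tau$, with values in $\Sc$, such that
$$\|B\|\lesssim\eta^2\ ,\qquad\big\|(i\d_\tau-\Lc)(r-B)\big\|\lesssim\eta^3\ .$$
\end{lem}
\begin{proof}
With $C_{jk}=2\pi\int h_0h_jh_kh_{j+k}$, we have
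$$Q=\bar v_0\sum_{j,k\ge2}C_{jk}\,r_jr_k\,h_{j+k}+2v_0\sum_{j,k\ge2}C_{jk}\,\bar r_kr_{j+k}\,h_j\ .$$
Let $\Omega_{jk}=1+a_{j+k}-a_j-a_k$. Since $(a_j)$ is convex, $\Omega_{jk}$ is nondecreasing in $j$ and in $k$. As $a_2=3/4$ and $a_4=35/64$, we get
$$3/64\le\Omega_{jk}\le1\qquad\text{for }j,k\ge2\ .$$
Let $B_1(r)$ and $B_2(r)$ be the two sums above, with $C_{jk}$ replaced by $C_{jk}/\Omega_{jk}$, and set
$$B=-\frac{B_1(r)}{v_0}+\frac{2B_2(r)}{\bar v_0}\ .$$
If $v_0$ and $r$ solved $i\d_\tau v_0=\mu v_0$ and $i\d_\tau r=\mu Ar$, we would have exactly $(i\d_\tau-\mu A)B=Q$. It remains to estimate $B$ and the other terms.

Choose $\gamma\in\Sc(\R)$ such that $1/\Omega=\int\gamma(t)e^{it(\Omega-1)}dt$ for $3/64\le\Omega\le1$. With $E_t=e^{itA}$,
\begin{equation}\label{eq:B}
\begin{split}
B_1(r)&=\int\gamma(t)\,E_t\T(E_{-t}r,h_0,E_{-t}r)\,dt\ ,\\
B_2(r)&=\int\gamma(t)\,\Pi E_{-t}\T(h_0,E_tr,E_tr)\,dt\ .
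\end{split}
\end{equation}
By \eqref{eq:S}, $\|Ar\|\lesssim\|r\|_S$, and therefore
$$\|E_tr\|_S\le\|r\|_S+C|t|\,\|Ar\|\lesssim\langle t\rangle\eta\ .$$
Using \eqref{eq:S} again, $B_\nu$ and its differential satisfy, for $\nu=1,2$,
$$\|B_\nu(r)\|\lesssim\eta^2\ ,\qquad\|dB_\nu(r)f\|\lesssim\eta\|f\|\ .$$
So the term $Q+\Pi\T(r)$ in \eqref{eq:r} contributes $O(\eta^3)$ to $\d_\tau B$, and the remainder in \eqref{eq:b} contributes $O(\eta^4)$.

The last terms are $dB_\nu(r)(i\Pi K_br)-i\Pi K_bB_\nu(r)$. In \eqref{eq:B}, move $K_b$ through $\Pi$ and $E_{\pm t}$. By \eqref{eq:comm}, the commutators have norm $O(\langle t\rangle|b|)$ on $L^2$. Then apply \eqref{eq:leib}. The unbounded terms cancel, and the only one left is that in which $K_b$ falls on $h_0$, giving $bh_1$. The total is thus $O(|b|\,\|r\|^2)=O(\eta^2m)=O(\eta^3)$.
\end{proof}

\subsection{The linear r\'egime}
We now solve $i\d_\tau w=\Lc w$ approximately. The coefficients $\mu$ and $b$ are those of the exact solution, and we only use their size.

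\begin{lem}\label{lem:wkb}
There is a $C^1$ function $w=\Pi w$ of $\tau$, with values in $\Sc$, such that $w(0)=r^0$ and
\begin{equation}\label{eq:w}
\big\|(i\d_\tau-\Lc)w\big\|\lesssim m^{1/2}N^{-5/2}\ ,\qquad\|w\|_S\lesssim m^{1/2}N^{-1/4}\log N\ .
\end{equation}
Moreover $\|w\|=m^{1/2}(1+o(1))$ and $\|Pw\|+\|K_\pm w\|\lesssim Nm^{1/2}$. If $\tau'=\tau_1$, then
\begin{equation}\label{eq:final}
\big\|(\Delta+4N)w(\tau_1)\big\|\le\big(4\kappa^2+o(1)\big)Nm^{1/2}\ .
\end{equation}
\end{lem}
\begin{proof}
Put $\sigma=N^{-3/2}\tau\le\pi^{3/2}$ and $\beta=N^{3/2}b$. Then $\beta$ and $\mu-1$ are $O(\delta)$. Let $p_0(\xi)=2(\pi\xi)^{-1/2}$ and $p_1(\xi)=-p_0(\xi)/(8\xi)$. By \eqref{eq:aj} and \eqref{eq:circle}, on functions with frequencies in $[N/2,2N]$, the operator $N^{1/2}(i\d_\tau-\Lc)$ equals
\begin{equation}\label{eq:semi}
\frac iN\d_\sigma-\mu p_0\Big(\frac{D_\theta}N\Big)+2\operatorname{Re}(\beta e^{i\theta})\frac{D_\theta}N-\frac1N\Big(\mu p_1\Big(\frac{D_\theta}N\Big)-\beta e^{i\theta}\Big)\ ,
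\end{equation}
up to $O(N^{-2})$ in operator norm. Its principal Hamiltonian is
$$p(\sigma,\theta,\xi)=\mu p_0(\xi)-2\operatorname{Re}(\beta e^{i\theta})\,\xi\ .$$
Consider the bicharacteristic curve starting from $(\theta_0,1)$. It differs from $(\theta_0-\sigma/\sqrt\pi,1)$ by $O(\delta)$, and so do all its derivatives in $\theta_0$. Thus no caustic forms, and the eikonal equation
$$\d_\sigma\Phi+p(\sigma,\theta,\Phi')=0\ ,\qquad\Phi_{\mid\sigma=0}=\theta\ ,$$
has a solution on the whole time interval. Here primes denote $\theta$-derivatives. The function $\Phi-\theta$ is periodic, and $\Phi'-1=O(\delta)$ in every $C^k$ norm in $\theta$. Let $\alpha$ solve the transport equation
$$\d_\sigma\alpha+\d_\xi p(\sigma,\theta,\Phi')\,\alpha'=\Big(-\frac\mu2p_0''(\Phi')\Phi''-i\mu p_1(\Phi')+i\beta e^{i\theta}\Big)\alpha\ ,\qquad\alpha_{\mid\sigma=0}=\alpha_0\ ,$$
where $p_0''=d^2p_0/d\xi^2$. All the $\theta$-derivatives of $\alpha$ are bounded. We set
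$$w=m^{1/2}\,\Pi\big(\alpha e^{iN\Phi}\big)\ .$$

By integration by parts, the Fourier coefficients of $\alpha e^{iN\Phi}$ and of its $\sigma$-derivative are $O((N+|j|)^{-\infty})$ for $j\notin[N/2,2N]$. So $\Pi$ only produces negligible errors, and $p_0$ and $p_1$ may be cut off outside $[1/4,4]$. For $q\in C_c^\infty(\R)$, the standard expansion of a Fourier multiplier on an oscillating function is
$$e^{-iN\Phi}q\Big(\frac{D_\theta}N\Big)\big(\alpha e^{iN\Phi}\big)=q(\Phi')\alpha-\frac iN\Big(\frac{dq}{d\xi}(\Phi')\alpha'+\frac12\frac{d^2q}{d\xi^2}(\Phi')\Phi''\alpha\Big)+O(N^{-2})\ .$$
In \eqref{eq:semi}, the terms of order $1$ and $1/N$ cancel by the eikonal and transport equations. This gives the first estimate in \eqref{eq:w}. The second one is Lemma~\ref{lem:L4}. Since $\Lc$ is symmetric, $\|w\|=\|r^0\|+O(m^{1/2}/N)$. The bounds on $Pw$ and $K_\pm w$ follow from the localization in $j$.

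Finally, at $\sigma=\pi^{3/2}$ the support of $\alpha$ has turned by $-\pi+O(\delta)$. It is then contained in $\{|\theta|\le2\kappa\}$, where $|2(1+\cos\theta)-4|\le4\kappa^2$. Now \eqref{eq:final} follows from \eqref{eq:circle}.
\end{proof}

\subsection{Conclusion in dimension two}
Apply the $L^2$ estimate for the symmetric operator $\Lc$ to $r-B-w$. Lemmas~\ref{lem:nf} and \ref{lem:wkb} give
\begin{equation}\label{eq:close}
\|r-w\|\lesssim\eta^2+\eta^3N^{3/2}+m^{1/2}N^{-1}=o(\eta)\ .
\end{equation}
Hence $\|r\|=m^{1/2}(1+o(1))$ and $\|r\|_S\le\|w\|_S+C\|r-w\|=o(\eta)$. This improves \eqref{eq:boot}. Since $g$ stays near the identity and $|v_2|=o(|v_0|)$, the solution to \eqref{eq:g} can be continued. For large $N$, we can therefore take $\tau'=\tau_1$.

Consider the time $\tau_1$. Since $g$ is within $O(\delta)$ of the identity, $g^{-1}\Delta g-\Delta$ is a combination of $P$, $K_+$ and $K_-$ with coefficients $O(\delta)$. So \eqref{eq:final} also holds for $gw$. Let $\mathbf 1_N$ be the projection on the spatial frequencies $|\xi|^2\ge N$. For large $N$,
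$$\big\|(1-\mathbf 1_N)gw\big\|\le\frac1{3N}\big\|(\Delta+4N)gw\big\|\le\frac14m^{1/2}\ .$$
With \eqref{eq:close}, this gives $\|\mathbf 1_Ngr\|\ge\frac12m^{1/2}$. As $\psi=v_0gh_0+gr$, we conclude that
$$\big\||D|^s\psi(\tau_1)\big\|\ge\frac12N^{s/2}m^{1/2}-2\big\||D|^sh_0\big\|=\frac1{2\kappa^s}-2\big\||D|^sh_0\big\|\ .$$
Since $\kappa$ is arbitrarily small, this and \eqref{eq:initial} prove Proposition~\ref{prop:growth} for $n=2$.

\subsection{Dimension three}\label{sec:3d}
Let $\psi_{\rm pl}$ be one of the planar solutions just built, with datum $\varphi_{\rm pl}$. Fix a real function $\chi\in C_c^\infty(\R)$, equal to $1$ on $[0,1]$. The function
$$z^0(\tau,x)=\chi(x_3)\,\psi_{\rm pl}\big(\chi(x_3)^2\tau,x'\big)$$
belongs to $C^1([0,\tau_1];Z)$ and solves $i\d_\tau z^0=\T^0(z^0)$. By Lemma~\ref{lem:Z}, the maps $\T^\lambda$ are uniformly Lipschitz on bounded sets, so they converge to $\T^0$ uniformly on the compact set $z^0([0,\tau_1])$. By Gronwall's lemma, for small $\lambda$ the solution to $i\d_\tau z^\lambda=\T^\lambda(z^\lambda)$ with the same datum exists on $[0,\tau_1]$, and $z^\lambda(\tau_1)\to z^0(\tau_1)$ in $Z$.

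Now $\psi^\lambda(\tau,x)=z^\lambda(\tau,x',\sqrt\lambda\,x_3)$ solves \eqref{eq:CR} in $\R^3$, with a Schwartz datum. We have $\lambda^{1/4}\|\psi^\lambda(0)\|_{H^s}\le C\|\varphi_{\rm pl}\|_{H^s}$, where $C$ depends only on $\chi$ and $s$. By lower semicontinuity,
$$\liminf_{\lambda\to0}\lambda^{1/4}\big\||D|^s\psi^\lambda(\tau_1)\big\|\ge\big\||D_{x'}|^sz^0(\tau_1)\big\|\ge\big\||D|^s\psi_{\rm pl}(\tau_1)\big\|_{L^2(\R^2)}\ .$$
The ratio can thus be made arbitrarily large, and Proposition~\ref{prop:growth} is proved.

\section{Unbounded solutions}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{theo}]
For an integer $M\ge1$, let
$$\mathcal B_M=\Big\{u_0\in\Sigma^s\ ;\ \sup_{t\ge0}\|u(t)\|_{\Sigma^s}\le M\Big\}\ .$$
This set is closed in $\Sigma^s$, because the flow is continuous on $\Sigma$ and the $\Sigma^s$ norm is lower semicontinuous on $\Sigma$. Suppose that it contains a ball with centre $u_0$ and radius $\delta_0>0$. By \eqref{eq:equiv} and \eqref{eq:G}, for every $\varphi\in\Sc$,
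$$\limsup_{\e\to0}\|\e^sG_\e\varphi\|_{\Sigma^s}\le C_1\|\varphi\|_{H^s}\ ,$$
where $C_1$ depends only on $n$ and $s$. Take $\varphi$ and $\psi$ from Proposition~\ref{prop:growth}, with $\delta_1=\delta_0/(2C_1)$ and $M_1=2C_0M$. For small $\e$, the datum $u_0+\e^sG_\e\varphi$ belongs to $\mathcal B_M$. Proposition~\ref{prop:cross} then gives $\||D|^s\psi(\tau_1)\|\le C_0M$, a contradiction.

Each $\mathcal B_M$ thus has empty interior. By Baire's theorem, the complement of their union is a dense $G_\delta$ set. For $u_0$ in this set, $u$ is unbounded in $\Sigma^s$ on $\R_+$. By Proposition~\ref{prop:exist}, $\limsup_{t\to+\infty}\|u(t)\|_{H^s}=+\infty$. Since $\bar u(-t)$ is also a solution, the intersection of this set with its complex conjugate has the required properties.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $n=2$, $W=0$ and $v(t)=U(-t)u(t)$. The equation for $v$ is $\pi$-periodic in time. The change of variables \eqref{eq:lens} maps $u$, on $]-\pi/2,\pi/2[$, to a global solution $\psi$ of the cubic equation without potential, with $U_0(-T)\psi(T)=v(\arctan T)$. Hence $Sv(-\pi/2)=v(\pi/2)$, so $S$ preserves $\Sigma^s$, and
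$$S^kv(-\pi/2)=v(k\pi-\pi/2)\ .$$
Apply Theorem~\ref{theo} with initial time $-\pi/2$, and the first point of Proposition~\ref{prop:exist}.
\end{proof}

\end{document}
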